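\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\hm}{\widehat{M}}
\newcommand{\hx}{\hat{x}}
\newcommand{\hy}{\hat{y}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\mf}{\mathfrak}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\Heis}{\operatorname{Heis}}

\title[The Lorentzian Lichnerowicz conjecture for connected groups]{The real-analytic Lorentzian Lichnerowicz conjecture for connected groups}
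\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed, real-analytic Lorentzian manifold of dimension at least three which is not conformally flat. We prove that the identity component of its conformal group preserves a smooth metric in the conformal class. This was known in dimension three. In higher dimension, Dumitrescu, Frances, Melnick, Pecastaing and Zeghib had shown that each conformal vector field preserves such a metric locally. We also extend their local theorem to smooth metrics.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Ferrand and Obata \cite{Fe,Ob}, the round sphere is the only closed Riemannian manifold whose conformal group cannot be made isometric by rescaling the metric. In Lorentzian signature many closed manifolds have this property, and all known examples are conformally flat. In this article we prove that there are no other examples, provided that the metric is real-analytic and the group is connected.

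Manifolds are connected and have dimension $n\geq 3$ throughout.

\subsection{The Lorentzian Lichnerowicz conjecture}

A subgroup of $\Conf(M,g)$ is \emph{inessential} if it preserves a smooth metric in the conformal class $[g]$, and \emph{essential} otherwise. We use the same words for a conformal vector field and its flow. The field is \emph{locally inessential} at $x$ if it is Killing for a metric of the class defined near $x$. The following conjecture goes back to a question of D'Ambra and Gromov \cite{DG}.

\begin{conjecture}\label{conj}
A closed Lorentzian manifold with essential conformal group is conformally flat.
\end{conjecture}

Frances showed that the hypothesis does not determine the topology \cite{F05}, and that the conjecture fails in higher signature \cite{F15}. For real-analytic metrics, Frances and Melnick proved it for the identity component $\Conf(M,g)^0$ in dimension three \cite{FM3}, and Melnick and Pecastaing proved it for simply connected manifolds \cite{MP}. Pecastaing treated actions of noncompact simple groups \cite{P18} and of certain solvable groups \cite{P23}. Locally homogeneous structures are studied by Mehidi \cite{Meh} and by Leistner, Mehidi and Zeghib \cite{LMZ}.

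The closest result to ours is that of Dumitrescu, Frances, Melnick, Pecastaing and Zeghib \cite{DFMPZ}. On a closed, real-analytic Lorentzian manifold which is not conformally flat, they prove that every conformal vector field is locally inessential at every point. They conjecture that it is inessential \cite[Conjecture 2]{DFMPZ}. They also show, on a conformally flat example, that the local property does not imply the global one.

\subsection{Statement of the main theorem}

\begin{theorem}\label{thm.main}
Let $(M,g)$ be a closed, real-analytic Lorentzian manifold of dimension $\geq3$. If $(M,g)$ is not conformally flat, then $\Conf(M,g)^0$ is inessential. In particular, every conformal vector field is Killing for a smooth metric in $[g]$, defined on all of $M$.
\end{theorem}

This proves the real-analytic case of \cite[Conjecture 2]{DFMPZ}, and it extends the theorem of \cite{FM3} to all dimensions. By averaging, Conjecture \ref{conj} follows for every real-analytic metric whose conformal group has finitely many components.

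Our second result removes analyticity from the local theorem. Let $\Omega\subset M$ be the set of points having a conformally flat neighborhood.

\begin{theorem}\label{thm.smooth}
Let $(M,g)$ be a closed, smooth Lorentzian manifold of dimension $\geq 3$. Every conformal vector field is locally inessential at every point of $M\setminus\overline\Omega$.
\end{theorem}

For a real-analytic metric, $\Omega$ is empty or equal to $M$, so this contains the theorem of \cite{DFMPZ}. We do not prove Conjecture \ref{conj} in full. Groups with infinitely many components are not treated, and for smooth metrics our conclusion is only local.

\section{Reduction to flows with noncompact closure}

A relatively compact flow is inessential, by averaging. For the other flows we prove the following.

\begin{theorem}\label{thm.flow}
Let $(M,g)$ be closed, real-analytic and not conformally flat. Let $X$ be a conformal vector field whose flow $\{\varphi^t\}$ is not relatively compact in $\Conf(M,g)$. Then $X$ has no zero, is nowhere timelike, and is inessential.
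\end{theorem}

\subsection{Proof of Theorem \ref{thm.main}}

Let $G=\Conf(M,g)^0$, and write $f^*g=e^{2\lambda_f}g$ for $f\in G$. Every one-parameter subgroup is inessential, so $\sup_M|\lambda_f|$ is bounded on it. A connected Lie group is the product of a compact subgroup and finitely many one-parameter subgroups. Hence $\sup_M|\lambda_f|$ is bounded on $G$.

The functions $g(X,Y)$, for $X,Y\in\operatorname{Lie}(G)$, span a finite-dimensional space. The group $G$ acts on it by $\phi\mapsto e^{-2\lambda_f}\phi\circ f$. This action is bounded, so it preserves a scalar product. Let $\phi_0$ be the sum of the squares of an orthonormal basis. Then $\phi_0\circ f=e^{4\lambda_f}\phi_0$. If $\phi_0>0$ everywhere, the metric $\phi_0^{-1/2}g$ is $G$-invariant.

Suppose $\phi_0(x)=0$. The orbit of $x$ is then totally isotropic, so the identity component $K$ of its stabilizer has codimension at most one. By Theorem \ref{thm.flow} all one-parameter subgroups of $K$ are relatively compact, so $K$ is compact. If $K=G$, we average. Otherwise an $\Ad K$-invariant complement of $\operatorname{Lie}(K)$ is a line $\R X$, on which $K$ acts trivially. Then $G=K\exp(\R X)$, and averaging an $X$-invariant metric over $K$ gives a $G$-invariant one. \qed

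\subsection{Summary}

Put $q=g(X,X)$. Where $q\neq0$, the metric $g/|q|$ is invariant under the flow. The problem therefore lies near the \emph{null locus} $B=\{q=0\}$.

Section \ref{sec.stable} shows that stable sequences of conformal transformations force conformal flatness. This gives $q\geq0$, and also Theorem \ref{thm.smooth}. Section \ref{sec.null} shows that a part of $B$ containing all its minimal sets is laminated by lightlike submanifolds. If no leaf is compact, then $B$ is a Lorentzian submanifold. Compact leaves are excluded in Section \ref{sec.compact}, which is the heart of the proof. Section \ref{sec.metric} constructs an invariant metric near $B$.

\section{The Cartan geometry framework and Gromov's Frobenius theorem}

\subsection{Weights in $\mf{so}(2,n)$}

Let $\R^{2,n}$ have basis $e_0,\dots,e_{n+1}$ and quadratic form $2x_0x_{n+1}+2x_1x_n+x_2^2+\dots+x_{n-1}^2$. Put $E=\Span(e_2,\dots,e_{n-1})$ and $(a\wedge b)v=\langle b,v\rangle a-\langle a,v\rangle b$. Norms of tensors refer to the Euclidean structure in which the $e_k$ are orthonormal. Let $\g=\mf{so}(2,n)$ and
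\[
H_0=e_0\wedge e_{n+1},\qquad H_1=e_1\wedge e_n,\qquad H=H_0+H_1 .
\]
A tensor has \emph{weight} $(i,j)$ if it is an eigenvector of $H_0$ and $H_1$ with eigenvalues $i$ and $j$. We order weights lexicographically.

Lower indices refer to $H_0$. Thus $\g=\g_{-1}\oplus\g_0\oplus\g_1$, and $\g_{-1}$ has basis $E_k=e_k\wedge e_{n+1}$, $1\le k\le n$. Upper indices refer to $H_1$. Thus, in a tensor module $\V$, the subspace $\V^{\geq j}$ is the sum of the eigenspaces of $H_1$ with eigenvalue at least $j$. The subalgebra $\g^{\geq0}$ is the stabilizer of $\R e_1$, and $\g^1=e_1\wedge e_1^\perp$ is an abelian ideal in it. A \emph{null rotation} is a nonzero nilpotent element of $\mf{so}(1,n-1)\subset \g_0$.

Let $P=G_0\ltimes\exp\g_1$ be the stabilizer of the ray $\R_+e_0$ in $\OO(2,n)$. Let $Q<P$ be the stabilizer of $\R e_1$. The elements of $Q$ which multiply $e_0$ and $e_1$ by the same number form the group
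\[
Q_1=(e^{\R H}\times \OO(E))\ltimes\Heis,\qquad \mf{heis}=e_0\wedge E+e_1\wedge E+\R\, e_0\wedge e_1 .
\]

\subsection{The Cartan connection}

The class $[g]$ determines a principal $P$-bundle $\pi:\hm\to M$ with a normal Cartan connection $\omega$ \cite[Sec.~1.6]{CS}. We call the points of $\hm$ \emph{frames}. A frame identifies $T_xM$ with $\g_{-1}$. For $\xi\in\g$, let $\hat\xi=\omega^{-1}(\xi)$, and let $\exp(\hx,t\xi)$ be its integral curve through $\hx$. The curvature function $\kappa$ is given by
\begin{equation}\label{eq.bracket}
\omega[\hat\xi,\hat\eta]=[\xi,\eta]-\kappa(\xi,\eta).
\end{equation}
It takes values in $\wedge^2(\g/\p)^*\otimes\p$ and satisfies $\kappa(\xi,\eta)e_0=0$. It vanishes over an open set if and only if that set is conformally flat. Its weights satisfy $i\geq2$ and $j\geq-2$.

For a $P$-equivariant map $\psi:\hm\to\V$, define $D\psi:\hm\to\g^*\otimes\V$ by $D\psi(\xi)=\hat\xi\psi$. For $\xi\in\p$ we have $\hat\xi\psi=-\xi\cdot\psi$. It follows that all $D^r\kappa$ have weights with $i\geq2$.

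The group $\Conf(M,g)$ acts freely and properly on $\hm$, preserving $\omega$ \cite{Ko}. If $f(\hx)=\hy h$ with $h\in P$, we call $h$ a \emph{holonomy} of $f$. In that case
\begin{equation}\label{eq.equiv}
f(\exp(\hx,\xi))=\exp(\hy,\Ad (h)\xi)\,h,\qquad \psi(\hy)=h\cdot\psi(\hx)
\end{equation}
for every $f$-invariant equivariant map $\psi$.

A local conformal vector field $Y$ lifts to $\hm$, and we call $s_Y=\omega(Y)$ its \emph{value}. The value at one frame determines the germ of $Y$, and
\begin{equation}\label{eq.transport}
\hat\xi s_Y=[s_Y,\xi]-\kappa(s_Y,\xi).
\end{equation}

A \emph{density of weight $w$} is a function on $\hm$ with $\nu(\hx h)=\chi^w\nu(\hx)$ whenever $he_0=\chi e_0$. A metric $g$ in the class represents it by a function on $M$. Replacing $g$ by $\epsilon^{-2}g$ multiplies that function by $\epsilon^{-w}$. For example, $g(Y,Y)$ represents the density $\langle s_Ye_0,s_Ye_0\rangle$, of weight $2$. By \eqref{eq.transport},
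\begin{equation}\label{eq.dq}
\hat\xi\,\langle s_Ye_0,s_Ye_0\rangle=-2\langle \xi e_0,s_Y^2e_0\rangle .
\end{equation}

\subsection{The real-analytic case}

Let $(M,g)$ be closed and real-analytic. Fix a conformal vector field $X$ on $M$, and put
\[
s=s_X,\qquad \Phi=(D^rs,D^r\kappa)_{r\geq0}.
\]
A \emph{local automorphism} is a local conformal map preserving $X$. We use three known results.

\begin{enumerate}[(i)]
\item Local conformal vector fields are analytic and can be continued along any path \cite{Am}.
\item \emph{The Frobenius theorem} (\cite{Gr,Mel,P16}; see \cite[Sec.~3.2]{FM3}). There is $r_0$ such that two frames are related by a local automorphism if and only if the terms of $\Phi$ of order $\le r_0$ agree at them. A vector $\xi\in\g$ is the value at $\hx$ of a local conformal field commuting with $X$ if and only if $\hat\xi\Phi(\hx)=0$. In particular the stabilizer $I<P$ of $\Phi(\hx)$ is algebraic. Its Lie algebra $\mf i$ consists of the values of those fields which vanish at $\pi(\hx)$.
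\item \emph{Linearizability} (\cite[Thm 1.2]{FM13}, \cite[Prop.~4.2]{F12b}). Suppose $M$ is not conformally flat. If a local conformal field vanishes at $x$, then its value lies in $\g_0$ for some frame over $x$.
\end{enumerate}

\section{Stable sequences imply conformal flatness}\label{sec.stable}

In this section $(M,g)$ is closed and smooth. Following Frances \cite{F07,F12a}, we say that $(f_k)\subset\Conf(M,g)$ is \emph{stable at $x$} if $f_k(\hx_k)=\hy_kh_k$, where $\hx_k\to\hx\in\hm_x$, the sequence $(\hy_k)$ is bounded, $h_k\to\infty$, and
\[
\|h_k\|\lesssim|h_ke_0| .
\]
Write $h_k=\ell_k\exp\xi_k$ with $\ell_k\in G_0$ and $\xi_k\in\g_1$. The inequality means that $\xi_k$ and $\Ad(\ell_k)|_{\g_{-1}}$ are bounded.

\begin{proposition}\label{prop.stable}
If a sequence is stable at $x$, then $x\in\Omega$.
\end{proposition}

The contracting case and the three-dimensional case are due to Frances \cite{F07,F12a}. In the remaining case, we use a Penrose limit \cite{Pen} to embed a plane wave in $M$.

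\subsection{Plane waves in closed manifolds}

For an open interval $J$ and a smooth family $A(u)$ of symmetric matrices, consider
\begin{equation}\label{eq.wave}
2\,du\,dv+\langle A(u)x,x\rangle\,du^2+|dx|^2\qquad\text{on } D=J\times\R^{n-2}\times\R .
\end{equation}
This metric is conformally flat exactly when the trace-free part $A_0$ of $A$ vanishes. For homogeneous plane waves, the following obstruction is noted by Marolf and Ross \cite{MR}.

\begin{lemma}\label{lem.wave}
If $D$ embeds conformally as an open subset of $M$, then $A_0\equiv0$.
\end{lemma}

\begin{proof}
Suppose not. We may assume that $J=(-3\delta,3\delta)$, that $|A_0|$ is bounded below on $J$, and that $9\delta^2\sup\|A\|\le1$. Fix a Riemannian metric on $M$.

Let $w$ be null with $du(w)\neq0$, and let $W$ be the Weyl tensor. The operator $W(\cdot,w)w$ on $w^\perp/w$ is conjugate to $\pm du(w)^2A_0(u)$. Since $W$ is bounded on $M$, we get $|du(w)|\lesssim|w|$ on $D$. Null geodesics of \eqref{eq.wave} with $du\ne0$ solve a linear equation, so they are defined for all $u\in J$. Hence there is $r>0$ with the following property. Every null geodesic segment of $M$ of length $\le r$, starting in $D\cap\{|u|\le\delta\}$ and not tangent to $\partial_v$, stays in $D$, and $u$ varies by at most $\delta$ along it.

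A subsequence of the points $z_k=(0,0,-k)$ converges to some $z\in M$. Take a convex neighborhood of $z$ in which null segments have length $\le r$. Passing to a subsequence, we time-orient it so that $du\geq0$ on the future cone at each $z_k$. Choose a future null ray $\gamma_k$ from $z_k$ with $du>0$. Choose a small open set $V$ in the chronological future of $z$, close to $z$.

For large $k$, each point of $V$ is reached from $\gamma_k$ by a future null segment. The points for which this segment starts tangent to $\partial_v$ lie in a two-dimensional set, which has measure zero. So some $y\in V$ avoids these sets for all $k$. Then $y=(u_1,x_1,v_1)$ lies in $D$. It is joined to each $z_k$ by a broken null curve in $D$, parametrized by $u\in[0,u_1]$. Since $x(0)=0$ on this curve, the Poincar\'e inequality gives
\[
2(v_1+k)=-\int_0^{u_1}\big(|\dot x|^2+\langle Ax,x\rangle\big)\,du\le0 .
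\]
This fails for large $k$.
\end{proof}

\subsection{Proof of Proposition \ref{prop.stable}}

We use the Cartan decomposition of $G_0$, absorb bounded factors in the frames, and extract a subsequence. We may then assume $\hy_k\to\hy$ and
\[
h_k=\exp(\alpha_kH_0+\beta_kH_1),\qquad \alpha_k\geq\beta_k\geq0,\qquad\alpha_k\to\infty,
\]
with either $\alpha_k-\beta_k\to\infty$ or $\alpha_k=\beta_k$. In the first case $h_k^{-1}\to0$ on the module of $\kappa$, while $\Ad h_k$ is bounded on $\g_{-1}$. Then \eqref{eq.equiv} gives $\kappa(\exp(\hx,\xi))=0$ for small $\xi\in\g_{-1}$, so $x\in\Omega$.

Assume $\alpha_k=\beta_k$. Then $\Ad h_k$ fixes $E_1$ and contracts $\mf n=\Span(E_2,\dots,E_n)$. For $\zeta\in\mf n$, put
\[
\sigma_k(u,\zeta)=\exp(\exp(\hx_k,uE_1),\zeta).
\]
By \eqref{eq.equiv}, there is an interval $J\ni0$ such that $\pi\circ\sigma_k$ is defined and is an embedding on domains exhausting $D=J\times\mf n$.

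Moreover $\kappa\circ\sigma_k$ converges locally uniformly on $D$. Its limit $\kappa^0(u)$ is the component of weight $(2,-2)$ of $\kappa(\exp(\hy,uE_1))$, because all other weights have $i+j>0$. This component vanishes on $\mf n\times\mf n$, takes values in $e_n\wedge E$, and kills $E_n$.

Let $(\dot u,\dot\zeta)$ be a tangent vector at $(u,\zeta)$, and let $\eta(t)=\sigma_k^*\omega(\dot u,t\dot\zeta)$ at the point $(u,t\zeta)$. The structure equation gives
\[
\eta'=\dot\zeta-[\zeta,\eta]+\kappa(\zeta,\eta),\qquad\eta(0)=\dot uE_1 .
\]
Hence $\sigma_k^*\omega$ converges locally uniformly. Solving the equation with $\kappa^0$ in place of $\kappa$, we find the limit
\[
d\zeta+\Big(E_1+\kappa^0(\zeta,E_1)-\tfrac12[\zeta,\kappa^0(\zeta,E_1)]\Big)du .
\]
Write $\zeta=x+vE_n$. The last bracket is a multiple of $E_n$, quadratic in $x$ and independent of $v$. So the $\g_{-1}$-part of the limit defines a metric of the form \eqref{eq.wave}.

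We claim that a subsequence of $(\sigma_k)$ converges on all of $D$. Give $\hm$ the Riemannian metric for which $\omega$ is an isometry on each tangent space. The maps $(z,h)\mapsto\sigma_k(z)h$ pull $\omega$ back to parallelisms which converge on $D\times P$. So on a compact subset of $D$ the $\sigma_k$ are uniformly Lipschitz. Also, for some $r>0$ and all large $k$, the closed $r$-balls about their values on this subset are compact. If $\sigma_k(z)$ converges, the closed $r/2$-ball about the limit is therefore compact. Ascoli's theorem then gives convergence of a subsequence on a neighborhood of $z$ of uniform size. Starting from $z=0$, we obtain the claim.

The convergence is $C^1$, since $\sigma_k^*\omega$ converges. The limit projects to a conformal local diffeomorphism $D\to M$ sending $0$ to $x$. It is injective, being a limit of embeddings. By Lemma \ref{lem.wave}, $x\in\Omega$. \qed

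\begin{corollary}\label{cor.timelike}
Suppose the flow of a conformal field $X$ is not relatively compact. If $X$ is timelike at $x$, then $x\in\Omega$.
\end{corollary}

\begin{proof}
Write $\varphi^{k}(\hx)=\hy_k\ell_k\exp\xi_k$ with $(\hy_k)$ bounded. The holonomy diverges, while $\Ad(\ell_k\exp\xi_k)s_X(\hx)$ stays bounded. Thus $\ell_k$ is bounded on the timelike vector $X_x$, and hence on $\g_{-1}$. By duality, $\ell_k^{-1}$ is bounded on $\g_1$.

So the $\g_1$-component of $\Ad(\exp\xi_k)s_X(\hx)$ is bounded. Pair it with $X_x$. The part which is quadratic in $\xi_k$ is a nonzero multiple of
\[
2\xi_k(X_x)^2-\langle\xi_k,\xi_k\rangle\langle X_x,X_x\rangle ,
\]
which is a positive definite form. Hence $(\xi_k)$ is bounded, and $(\varphi^k)$ is stable at $x$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.smooth}}

This subsection is not needed for Theorem \ref{thm.main}. The technique of moving the base point in order to improve the holonomy comes from \cite{F12b,FM13}.

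\begin{lemma}\label{lem.move}
Let $x\notin\overline\Omega$ and $\hx\in\hm_x$. Suppose $f_k(\hx)=\hx h_k$ with $f_k\in\Conf(M,g)$ and $h_k\to\infty$. Then every limit point of $h_k/\|h_k\|$ has rank one, and its image is not $\R e_0$.
\end{lemma}

\begin{proof}
Write $h_k=l_k^{-1}a_km_k$. Here $l_k,m_k$ lie in the maximal compact subgroup of $\OO(2,n)$, and $a_k=\exp(\alpha_kH_0+\beta_kH_1)$ with $\alpha_k\geq\beta_k\geq0$. Identify $\OO(2,n)/P$ with the set of unit null vectors. Then $a_k$ maps $z_k=m_ke_0$ to $w_k=l_ke_0$.

Suppose a path from $z_k$ and its image under $a_k$ both have length $O(\eta)$, with $\eta$ small. Lift them to paths $m(t),l(t)$ of length $O(\eta)$ in the compact subgroup, starting at $m_k,l_k$. Let $\hx(t),\hy(t)$ be the curves from $\hx$ with $\omega$-velocities $m^{-1}m'$ and $l^{-1}l'$. Then
\[
f_k(\hx(t))=\hy(t)\,l(t)^{-1}a_km(t),
\]
since both sides have the same initial point and the same $\omega$-velocity. So we may \emph{move} $z_k,w_k$ to the endpoints, at the cost of moving the frames by $O(\eta)$.

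Suppose that, after at most two moves, $|a_kz_k|\gtrsim\|a_k\|$ or $|a_k^{-1}w_k|\gtrsim\|a_k\|$ along a subsequence. Then $(f_k)$ or $(f_k^{-1})$ is stable at a point near $x$. For small $\eta$ this contradicts Proposition \ref{prop.stable}. The paths below are arcs of conics, so it suffices to bound their diameters.

Assume that $\alpha_k-\beta_k$ is bounded. Decompose vectors as $z=z^++z^0+z^-$ according to the eigenvalues of $H$. By the preceding paragraph, $z_k^+\to0$ and $w_k^-\to0$. Note that $|z^0|^2\le2|z^+||z^-|$ for null $z$; in particular $z_k^+\neq0$. Move along $e^{tH}z_k$, $t\geq0$, until $|z^+|=\eta^2$. This path has diameter $O(\eta)$, and the diameter of its image tends to $0$. We reach the contradiction.

Thus $\alpha_k-\beta_k\to\infty$, and the limit has rank one. Its image is $\R e_0$ exactly when $w_k\to\pm e_0$. Assume this. If $z_k\to\pm e_{n+1}$, first move a distance $\eta$ along $e^{tH_0}z_k$, $t\geq0$; we still have $w_k\to\pm e_0$. So we may assume $z_k\to z\neq\pm e_{n+1}$.

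There is then a null vector $\nu\perp z$ with nonzero $e_0$-coordinate. Choose null vectors $\nu_k\perp z_k$ tending to $\pm\nu$, so that the $e_0$-coordinates of $z_k$ and $\nu_k$ have the same sign. Move along $z_k+t\nu_k$, $0\le t\le\eta$. The directions of $a_kz_k$ and $a_k\nu_k$ have the same limit, so the image path has diameter tending to $0$. At the endpoint, the $e_0$-coordinate is bounded away from $0$. This is again the contradiction.
\end{proof}

A vector field is locally inessential wherever it does not vanish. So let $X$ vanish at $x\notin\overline\Omega$, and let $s=s_X(\hx)\in\p$. It suffices to conjugate $s$ into $\mf{so}(1,n-1)\subset\g_0$. Indeed, the frames $\exp(\hx,\xi)$, $\xi\in\g_{-1}$, then define an invariant metric near $x$, by \eqref{eq.equiv}. If $\{e^{ts}\}$ is relatively compact, such a conjugation exists. Otherwise let $s=s_h+s_e+s_n$ be the Jordan decomposition.

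Suppose $s_h\neq0$, and conjugate it to $\alpha H_0+\beta H_1$. If $|\alpha|\neq|\beta|$, the image of the linear part of $X$ contains a timelike vector. Then $X$ is timelike at points tending to $x$, which contradicts Corollary \ref{cor.timelike}. If $|\alpha|=|\beta|$, we may assume $\alpha>0$ after reversing time. The top eigenspace of $s_h$ is a plane containing $e_0$, on which $s$ is scalar or a Jordan block with eigenvector $e_0$. Both cases contradict Lemma \ref{lem.move}.

So $s_h=0$. The nontrivial Jordan blocks of $s_n$ have sizes $(2,2)$, $(3,3)$, $(5)$ or $(3)$. The first two types give limits of rank two. In type $(5)$, the image of $s_n^4$ is the only null line in $\ker s_n$, so it is $\R e_0$. Lemma \ref{lem.move} leaves only $s_n=e'\wedge\theta$, with $e'$ null and not collinear with $e_0$, and with $\theta\perp e'$ not null.

Then $e_0\notin\operatorname{Im}s_n$. Since $s_ee_0=0$, also $e_0\notin\operatorname{Im}s=(\ker s)^\perp$. Hence $s$ kills a nondegenerate plane containing $e_0$, and is conjugate in $P$ into $\mf{so}(1,n-1)$. \qed

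\section{The structure of the null locus}\label{sec.null}

From now on we assume the hypotheses of Theorem \ref{thm.flow}. By Section \ref{sec.stable}, there is no stable sequence, and $q\geq0$. So $dq=0$ on $B$, and \eqref{eq.dq} gives
\begin{equation}\label{eq.s2}
s^2e_0\in\R e_0\qquad\text{over }B .
\end{equation}
Let $Z\subset B$ be the zero set of $X$. We write $s_n$ for the nilpotent part of $s$.

\subsection{Nonnegative frames}

Call a frame $\hx$ \emph{nonnegative} if every term of $\Phi(\hx)$ lies in the subspace $\V^{\geq0}$ of its module. This property is invariant under $Q$.

\begin{lemma}\label{lem.nonneg}
\begin{enumerate}[(a)]
\item If $\Phi(\hx)$ is annihilated by $e_1\wedge\theta$, with $\theta\perp e_1$ spacelike, then $\hx$ is nonnegative.
\item Through a nonnegative frame passes an integral manifold $\hat F$ of $\omega^{-1}(\g^{\geq0})$, made of nonnegative frames. It projects to a lightlike hypersurface $F$, whose null direction $\N$ is given by $E_1$.
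\item If $D^r\kappa\in\V^{\geq j}$ for all $r$ at one point of $\hat F$, the same holds on $\hat F$. If a conformal field has value in $\g^1$ at one point of $\hat F$, the same holds on $\hat F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), the element $e_1\wedge\theta$ belongs to an $\mf{sl}_2$-triple with semisimple element $2H_1$, and highest weight vectors have nonnegative weight.

Contraction with $\xi\in\g^{\geq0}$ preserves $\V^{\geq j}$. By Taylor's formula, nonnegativity and the first condition in (c) are therefore preserved by the flow of $\hat\xi$. By \eqref{eq.bracket}, all iterated brackets of these fields lie in $\omega^{-1}(\g^{\geq0})$ at nonnegative frames. Nagano's theorem \cite{Na} gives (b). The last assertion follows from \eqref{eq.transport}, because $[\g^1,\g^{\geq0}]$ and $\kappa(\g^1,\g^{\geq0})$ lie in $\g^1$.
\end{proof}

\subsection{Isotropy along minimal sets}

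\begin{lemma}\label{lem.zero}
Over each point of $Z$ there is a nonnegative frame in which $s=R+e_1\wedge e$, with $R\in\mf{so}(E)$ and $0\neq e\in\ker R\subset E$.
\end{lemma}

\begin{proof}
By linearizability we may assume $s=\alpha H_0+A$ with $A\in\mf{so}(1,n-1)$. Since $q\geq0$, the image of the linear part $A-\alpha$ contains no timelike vector. If $\alpha\neq0$, this forces $s$ to be conjugate to $\alpha H+R$, and the flow or its inverse is stable. So $\alpha=0$, and $A$ is not loxodromic. It is not elliptic either, because the flow is not relatively compact. This gives the form of $s$. Since $s$ annihilates $\Phi(\hx)$, so does $s_n=e_1\wedge e$. Now apply Lemma \ref{lem.nonneg}(a).
\end{proof}

The next lemma uses the principle that recurrence produces isotropy \cite[Sec.~3.4]{FM3}.

\begin{lemma}\label{lem.minimal}
Let $T\subset B\setminus Z$ be a compact minimal set of the flow. Let $\hx$ be a frame over a point of $T$ with $se_0=e_1$, and let $I$ be the stabilizer of $\Phi(\hx)$. Then $\hx$ is nonnegative. The frames over $T$ where $\Phi=\Phi(\hx)$ form a principal $I$-bundle. The group $I$ is compact modulo a nontrivial normal vector subgroup $U$, whose Lie algebra $\mf u$ lies in $\g^1$.
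\end{lemma}

\begin{proof}
The map $\Phi$ is invariant under the flow, and orbits of algebraic actions are locally closed. By minimality and the Frobenius theorem, $\Phi$ maps $\pi^{-1}(T)$ into a single $P$-orbit. This gives the $I$-bundle. The holonomy of $\varphi^t$ can thus be taken in $I$, and it diverges.

We have $I<Q_1$. Put $U=I\cap\Heis$. If $U$ were trivial, $I$ would be conjugate into $e^{\R H}\times\OO(E)$, and some sequence in the flow would be stable. So there is $0\neq\xi\in\mf u$.

By linearizability, $\xi$ is conjugate in $P$ to a null rotation. Thus $\xi=e'\wedge\theta$, with $\theta\perp e'$ spacelike, and $e'$ null and not collinear with $e_0$. As $\xi\in\mf{heis}$, the image $\R e'$ of $\xi^2$ lies in $\Span(e_0,e_1)$, so we may take $e'=e_1+te_0$. From $[s,\xi]=0$ we get $se'=0$, that is, $s^2e_0+te_1=0$. By \eqref{eq.s2}, $t=0$. Hence $\mf u\subset\g^1$, and $\hx$ is nonnegative.

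If $I/U$ were noncompact, the algebraic group $I$ would contain a $\Heis$-conjugate of $e^{\R H}$. Then $H$ would annihilate all $D^r\kappa$ at some nonnegative frame. But their weights there satisfy $i+j\geq2$. So they would all vanish, and $M$ would be conformally flat.
\end{proof}

\subsection{A lamination}

Call a frame over $x\in B$ \emph{adapted} if $\R e_1$ is the line $\R se_0$ when $x\notin Z$, or the image of $s_n^2$ when $x\in Z$. The adapted frames over $x$ form a $Q$-orbit. Let $\Lambda\subset B$ be the set of points whose adapted frames are nonnegative. It is invariant under local automorphisms. By Lemmas \ref{lem.zero} and \ref{lem.minimal}, it contains $Z$ and every minimal set in $B$. For $x\in\Lambda$, let $F_x$ be the hypersurface which Lemma \ref{lem.nonneg} associates to an adapted frame.

\begin{lemma}\label{lem.plaque}
Let $x\in\Lambda$.
\begin{enumerate}[(a)]
\item In some adapted frame, $s\in R+\g^1$ with $R\in\mf{so}(E)$.
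\item Near $x$, the set $B\cap F_x$ is an analytic submanifold $\Pi_x\subset\Lambda$, with tangent space $\R E_1\oplus\ker R$ at $x$. Over $\Pi_x$, the frames of $\hat F$ are adapted, $X$ is tangent to $\N$, and the eigenvalues of $s$ are constant.
\item Near $x$, the set $B$ lies in an analytic Lorentzian submanifold $M_x$ of dimension $\dim\Pi_x+1$, transverse to $F_x$. If $x\in Z$, then $B=\Pi_x$ near $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
In an adapted frame $s^2e_0=0$. Off $Z$, this follows from \eqref{eq.s2} and $se_1\in\R e_1$. We differentiate \eqref{eq.dq} in the direction $\xi=w\wedge e_{n+1}\in\g_{-1}$. Up to a positive factor, the Hessian of $q$ at $x$ is
\begin{equation}\label{eq.hess}
w\mapsto\langle sw,sw\rangle+\langle w,\kappa(s,\xi)se_0\rangle=\langle sw,sw\rangle+c\,\langle w,e_1\rangle^2 .
\end{equation}
Here $c$ is a constant, which is zero if $x\in Z$. The equality holds because $\kappa(E_1,\g^{\geq0})$ kills $e_1$, while $\kappa(E_1,E_n)$ preserves $\R e_1$.

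For $x\in Z$, part (a) is Lemma \ref{lem.zero}. For $x\notin Z$, normalize $se_0=e_1$. Then $s\in R+e_0\wedge e'+\g^1$ with $e'\in E$. Conjugating by $\exp(e_0\wedge E)$, we may assume $Re'=0$. The vector $e'$ is then isotropic for the semidefinite form \eqref{eq.hess}, so it lies in its kernel. Thus $0=\langle se',se_n\rangle=-|e'|^2$. This proves (a).

Let $\xi\in\R E_1\oplus\ker R$. By \eqref{eq.transport}, $s$ remains in $R+\g^1$ along $\exp(\hx,t\xi)$. These curves sweep out a submanifold $\Pi_x\subset B\cap F_x$ with the properties listed in (b). On $T_xF_x$, the form \eqref{eq.hess} is the square of the norm of $R$ applied to the $E$-component. Its kernel is $T_x\Pi_x$. So $\Pi_x$ is all of $B\cap F_x$ near $x$.

Choose analytic coordinates $(y,y')$ such that the $y'$-directions at $x$ span $\operatorname{Im}R$. Put $M_x=\{\partial_{y'}q=0\}$. This is a submanifold containing $B$ near $x$, and $T_xM_x\cap T_xF_x=T_x\Pi_x$. So it is transverse to $F_x$, and Lorentzian. If $x\in Z$, the kernel of the whole form \eqref{eq.hess} is $T_x\Pi_x$, so $B=\Pi_x$ near $x$.
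\end{proof}

It follows that adapted frames vary continuously over $B$, even at $Z$. Hence $\Lambda$ is compact. The plaques $\Pi_x$ fit together into \emph{leaves}, which partition $\Lambda$.

\begin{proposition}\label{prop.dichotomy}
Suppose no leaf is compact. Then $Z=\emptyset$ and $B=\Lambda$. Each component of $B$ is an analytic Lorentzian submanifold, in which the leaves are hypersurfaces.
\end{proposition}

\begin{proof}
Call $x\in\Lambda$ \emph{regular} if $M_x\subset\Lambda$ near $x$. This is an open condition in $\Lambda$, and points of $Z$ are not regular. If $x$ is not regular, then $\Lambda$ lies, near $x$, in a proper analytic subset of $M_x$.

Suppose $x$ is a limit of regular points of $\Pi_x$. Then $\Lambda$ contains open subsets of $M_x$ arbitrarily close to $x$, so $x$ is regular. Thus the non-regular points form a compact union of leaves.

Let $L$ be one of these leaves, and let $y\in\overline L$. The eigenvalues of $s$ at $y$ are the same as on $L$, so $\dim M_y=\dim L+1$. For $x\in L$ near $y$, the set $F_x\cap M_y$ is a hypersurface of $M_y$ of uniform size. It contains the germ of $L$ at $x$, so it lies in $L$ by analyticity. A proper analytic subset of $M_y$ has locally finite volume in codimension one. So only finitely many such hypersurfaces come near $y$. Hence $L$ is compact, contrary to the hypothesis.

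All points of $\Lambda$ are therefore regular, and $\Lambda$ is open in $B$. Every orbit in $B$ accumulates on a minimal set, which lies in $\Lambda$. Since $\Lambda$ is invariant, $B=\Lambda$.
\end{proof}

\section{A compact leaf implies conformal flatness}\label{sec.compact}

\begin{proposition}\label{prop.compact}
Under the hypotheses of Theorem \ref{thm.flow}, no leaf is compact.
\end{proposition}

Suppose $L$ is a compact leaf, and put $L^*=L\setminus Z$. Let $F$ be the germ of hypersurface along $L$ formed by the $F_x$. We will show that the flow on $L^*$ is linear on tori, with a speed that has no critical point. Following the gradient of the speed then forces the curvature to vanish.

\subsection{Local torus actions}

\begin{lemma}\label{lem.avoid}
The orbit closure of a point of $L^*$ is contained in $L^*$.
\end{lemma}

\begin{proof}
The eigenvalues of $s$ are constant on $L$, so $s_n$ is continuous over $L$. In adapted frames $s_n\in\g^1$, so $s_n^2$ has weight $(0,2)$. It is nonzero near $Z$.

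Suppose an orbit accumulates on $Z$. Take an adapted frame $\hx$ over a point of this orbit where $s_n^2\neq0$. Write $\varphi^{t_k}(\hx)=\hy_kh_k$, where the $\hy_k$ are adapted and converge to a frame over $Z$. Then $h_k\in Q$. Let it multiply $e_0$ by $e^{\alpha_k}$ and $e_1$ by $\pm e^{\beta_k}$.

Applying \eqref{eq.equiv} to $s_n^2$ shows that $\beta_k$ is bounded. Applying it to the $E_1$-component of $s$ gives $e^{\beta_k-\alpha_k}\to0$. Some $D^r\kappa(\hx)$ is nonzero. Let $(i,j)$ be its lowest weight. The norm of this component of $D^r\kappa(\hy_k)$ is proportional to $e^{i\alpha_k+j\beta_k}$, which tends to infinity since $i\geq2$. This is absurd.
\end{proof}

We use the following theorem of Caron and Carri\`ere \cite{CC,Ca}. If a closed manifold carries a one-dimensional oriented Lie foliation with dense leaves, then it is a torus and the transverse Lie algebra is abelian.

\begin{lemma}\label{lem.torus}
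Each point of $L^*$ has a neighborhood in $M$ carrying a conformal action of a torus $\T$ which commutes with $X$. The torus is the closure of the flow of a field $C^\circ$ which spans $\N$ along $L$.
\end{lemma}

\begin{proof}
It suffices to treat a neighborhood of a minimal set $T\subset L^*$. Indeed, the trace on $L$ of such a neighborhood is invariant under $\varphi^t$, and Lemma \ref{lem.avoid} applies. Let $\hx,I,U$ be as in Lemma \ref{lem.minimal}.

\emph{Step 1: a homogeneous space.} Let $\hat O$ be the set of frames over $L$ where $\Phi=\Phi(\hx)$. This is an analytic set on which local automorphisms act transitively. So it is a submanifold, and $\omega(T\hat O)$ is a constant subspace $\mf l\subset\g^{\geq0}$. By \eqref{eq.bracket}, the fields $\hat\xi$, $\xi\in\mf l$, form a Lie algebra on $\hat O$. The element $s$ is central in it, because $\hat s$ is the lift of $X$ there.

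The subspace $\mf v=\mf l\cap\g^1$ is an abelian ideal, and it contains $\mf u$ with codimension at most one. Put $\mf v'=\mf v$ if $\mf v\neq\mf u$, and $\mf v'=\mf u\oplus\R s$ otherwise. This is an abelian ideal contained in $\R s+\mf i$, so its fields are complete. They define an action of a vector group $V'$, whose orbits project to orbits of $X$. The subgroup $U<V'$ has codimension one. It acts freely, properly and cocompactly on $\hat O\cap\pi^{-1}(T)$. Choose a minimal closed $V'$-invariant subset $\hat T$ of this set. We may assume $\hx\in\hat T$.

Since $\mf v'$ is an ideal, the local group of $\mf l$ permutes the $V'$-orbits. By cocompactness, a fixed neighborhood of the identity in it acts on all of $\hat T$. By minimality, an element which sends one point of $\hat T$ into $\hat T$ preserves $\hat T$. Such elements form a closed local subgroup, with Lie algebra $\mf s\supset\mf v'$. Hence $\hat T$ is a submanifold on which the fields of $\mf s$ are complete and transitive. We can write $\hat T=\Gamma\backslash S$, with $S$ simply connected and $\Gamma$ discrete.

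\emph{Step 2: a bounded orbit.} The $V'$-orbits define a one-dimensional Lie foliation with dense leaves on the closed manifold $\hat T/U$. Its transverse group is $S/V'$. By the theorem of Caron and Carri\`ere, $\Gamma\cong\mathbf Z^d$ and $S/V'\cong\R^{d-1}$ for some $d\ge1$. The image of $\Gamma$ in $S/V'$ is dense. So $\Gamma$ is generated by its elements whose image lies in a given small ball.

If $A\in\mf s$ has small image in $\mf s/\mf v'$, the eigenvalues of $\operatorname{ad}A$ are small. It follows that each of these generators has a unique logarithm with small image. For two generators $\gamma,\gamma'$, uniqueness gives $\Ad(\gamma)\log\gamma'=\log\gamma'$. Hence $[\log\gamma,\log\gamma']=0$.

The logarithms thus span an abelian subalgebra $\mf t$. The set $\exp^{-1}(\Gamma)\cap\mf t$ is a lattice in $\mf t$ which maps onto $\Gamma$. So the orbit $\hx\exp\mf t$ is a compact torus, and $\dim\mf t\geq d$. Therefore $\mf t\cap\mf v'\neq0$. On the other hand $\mf t\cap\mf u=0$, because $U$ acts properly. So there is $\xi\in\mf t\cap\mf v'$ with $\xi e_0=e_1$. The closure $\hat T_0$ of its orbit through $\hx$ is compact and projects onto $T$.

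\emph{Step 3: the field.} Each $\hy\in\hat T_0$ determines the germ of a conformal field commuting with $X$, with value $\xi$ at $\hy$. Since $\mf t$ is abelian, these germs agree for nearby points of $\hat T_0$.

Suppose $\hy$ and $\hy k$ both lie in $\hat T_0$, with $k\in I$. Then $\xi$ and $\Ad(k)\xi$ both have bounded orbits through $\hy$. They commute, and their difference lies in $\mf u$. So they are equal. The germs therefore define a single field $C^\circ$ near $T$.

The lifted flow of $C^\circ$ preserves the compact set $\hat T_0$. By \eqref{eq.equiv}, the flow is defined for all time and equicontinuous on an invariant neighborhood of $T$. Its closure is a torus. Finally, $\xi\in\R s+\g^1$, so $C^\circ$ is tangent to $\N$ along $L$ by Lemma \ref{lem.nonneg}(c).
\end{proof}

On $L^*$ we can thus write locally $X=\rho\,C^\circ$. The function $\rho$ is constant along $\N$, and the orbit closures of $X$ are the $\T$-orbits. The restriction $C^\circ|_L$ is unique up to a constant factor. Indeed, the ratio of two such fields is constant along $\N$, and if it had nonzero differential, their flows could not both be equicontinuous.

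\subsection{Two null conformal fields}

Let $\mathcal V$ be the local system on $L$ of germs of conformal fields which commute with $X$ and have values in $\g^1$ on $\hat F$. These fields are tangent to $\N$ along $F$.

Suppose $0\neq Y\in\mathcal V$ vanishes at $y\in L$. In the frame of Lemma \ref{lem.plaque}(a), its value is $e_1\wedge(e+te_0)$ with $e\in E$. Linearizability gives $e\neq0$, and commutation with $s$ gives $Re=0$. Thus:
\begin{equation}\label{eq.star}
\text{the linear part of $Y$ at $y$ is a null rotation $e_1\wedge e$, with $e\in T_yL$.}
\end{equation}
In particular, an element of $\mathcal V$ is determined by its restriction to $L$.

\begin{lemma}\label{lem.speed}
The function $\rho$ has no critical point. There are unique $X',C\in\mathcal V$ which restrict to $X$ and $C^\circ$ on $L$. They commute with each other and with $\T$.
\end{lemma}

\begin{proof}
Let $y\in L^*$. Its orbit closure is minimal, so Lemma \ref{lem.minimal} applies at $y$. The field $X-\rho(y)C^\circ$ vanishes at $y$. Consider the Jordan decomposition of its value in $\mf i$.

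The semisimple part is elliptic. It acts trivially on $T_yL$, because the linear part of $(\rho-\rho(y))C^\circ|_L$ is nilpotent. So the corresponding field vanishes on $L$. The nilpotent part lies in $\mf u$. It is nonzero, because the lifted orbits of $C^\circ$ are bounded and those of $X$ are not.

Hence $(\rho-\rho(y))C^\circ|_L$ is the restriction of a nonzero element of $\mathcal V$. By \eqref{eq.star}, $d\rho_y\neq0$. Taking two nearby points with different values of $\rho$, we obtain $X'$ and $C$. The commutation relations hold on $L$, so they hold by uniqueness.
\end{proof}

By uniqueness and analytic continuation, $X'$ is defined on a neighborhood of all of $L$. The field $C$ is defined locally, up to a constant factor. We extend $\rho$ to $F$, near $L^*$, by $X'=\rho C$. It is still constant along $\N$.

\begin{lemma}\label{lem.curve}
There is a curve $c:(-\infty,0]\to L^*$ with relatively compact image, a branch of $C$ along $c$, and an analytic metric $g'=\epsilon^{-2}g$ on a neighborhood of a lift of $c$ to the universal cover, such that:
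\begin{enumerate}[(a)]
\item $\rho(c(t))=e^t$, and $c$ is orthogonal to the level sets of $\rho$ in $F$;
\item $X'$ and $C$ are Killing fields of $g'$;
\item $\epsilon(c(t))\to0$ as $t\to-\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ be the vector field on $L^*$ which satisfies $d\rho(\xi)=\rho$, is $g$-orthogonal to the level sets of $\rho$, and is orthogonal to $\N$ for an auxiliary Riemannian metric. It does not depend on the choice of $C$. By \eqref{eq.star}, applied to $X'-\rho(y)C$, it is also orthogonal to the level sets in $F$.

We first show that $Z$ is repelling for $\xi$. Near $z\in Z\cap L$, the set $Z\cap L$ is a hypersurface of $L$, by \eqref{eq.star} applied to $X'$. Continue $C$ from one side of it to a neighborhood of $z$. Suppose $C(z)=0$. By \eqref{eq.star}, the zero set of $C$ in $L$ is a hypersurface. It does not enter the chosen side, so it is tangent to $Z\cap L$ at $z$. Then some $C-aX'$ has zero linear part at $z$, hence vanishes. This contradicts $d\rho\neq0$.

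So $C(z)\neq0$, and $\rho$ extends to a defining function of $Z\cap L$. Near $Z$, the distance to $Z$ therefore increases along $\xi$. Any forward orbit of $\xi$ thus has a compact limit set in $L^*$. We take for $c$ a backward orbit in this limit set, and normalize $C$ so that (a) holds.

Let $T_t$ be the orbit closure of $c(t)$ under $\varphi$. Modulo $\N$, the field $\xi$ is $\T$-invariant. So the stabilizer of $c(t)$ in $\T$ is locally constant, and the tori $T_t$ all have the same dimension $d$.

Choose $C_1,\dots,C_{d-1}$ in the Lie algebra of $\T$ which, together with $C$, give a basis of the tangent space of $T_0$. Continue them along $c$. They commute with $X'$ and $C$. On $L$ they remain generators of the local torus actions, since these actions are determined on $L$ by $\R C$. The volume of $T_t$ with respect to the framing $(C,C_1,\dots,C_{d-1})$ is constant.

Finitely many torus actions cover the closure of $c$, and their orbits have bounded Riemannian volume. So $|C\wedge C_1\wedge\dots\wedge C_{d-1}|\lesssim1$ along $c$. Now $|C|\asymp e^{-t}$, and $g$ is positive definite on $TL/\N$. We obtain
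\[
0<\det\big(g(C_a,C_b)\big)^{1/2}\lesssim e^t\qquad\text{at }c(t).
\]
If $d=1$, the determinant is $1$, which is absurd. So $d\geq2$. Then the function $\epsilon=\det(g(C_a,C_b))^{1/(2d-2)}$ satisfies (b) and (c).
\end{proof}

\subsection{Vanishing of invariant densities}

In this subsection \emph{invariant} means invariant under $X'$ and $C$, and $\nabla$ is the connection of $g'$.

Let $A$ be a linear combination of $X'$ and $C$. By \eqref{eq.dq}, $g'(A,A)$ vanishes to second order along $F$, so $\nabla_AA=0$ there. The Killing field $C$ spans $\N$. So the second fundamental form of $F$ is both symmetric and skew, and $F$ is totally geodesic. The metric $g'$ induces a Riemannian metric on the local quotient $F/\N$.

For $y\in F$ near $c$, put $Y_y=X'-\rho(y)C$. Its linear part at $y$ is a null rotation, whose image is spanned by $\N$ and the gradient of $\rho$. Its zero set is totally geodesic, and equals the level set of $\rho$ through $y$. It follows that the flow of $\operatorname{grad}\log\rho/|\operatorname{grad}\log\rho|^2$ on $F/\N$ has two properties:
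\begin{equation}\label{eq.slow}
\begin{gathered}
\text{it maps level sets of $\rho$ isometrically to level sets,}\\
\text{and it preserves the restriction to $F$ of every invariant function.}
\end{gathered}
\end{equation}
The curve $c$ projects to an orbit of this flow.

Near $y=c(t)$ we can write $g'(Y_y,Y_y)=u^2$, where $u$ is an invariant analytic defining function of $F$. By \eqref{eq.slow}, the ratio of two such functions is constant along $c$. We rescale them by constants so that $du$ is well defined along all of $c$.

\begin{lemma}\label{lem.du}
For the auxiliary Riemannian norm, $|du|\gtrsim\epsilon^{-2}$ along $c$.
\end{lemma}

\begin{proof}
Let $N$ be the $g'$-gradient of $u$, and write $X'=fN$ along $c$. Then $du=f^{-1}\epsilon^{-2}g(X',\cdot)$. So we must show that $f$ is bounded.

For $A,A'\in\Span(X',C)$, the function $g'(A,A')/u^2$ is analytic and invariant. So it equals a constant $\beta(A,A')$ along $c$. Along $F$, the endomorphism $\nabla A$ maps $TF$ into $\N$ and kills $\N$. Hence $\nabla A=N\wedge b_A$ with $b_A\in TF$.

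We now work at $y=c(t)$, with $Y=Y_y=X'-e^tC$. Take $\bar N$ with $du(\bar N)=1$. Both $Y$ and $\nabla^2Y$ vanish at $y$. Evaluating the Hessian of $g'(A,Y)$ on $\bar N$ therefore gives $\beta(A,Y)=g'(b_A,b_Y)$. Also, $c'$ is collinear with $b_Y$ modulo $\N$, and $\nabla_{c'}Y=d\rho(c')C=X'$. Therefore
\[
\nabla_{c'}X'=\frac{\beta(X',Y)}{\beta(Y,Y)}\,X' .
\]

Next we show that $\nabla_{c'}N=0$. Since $[C,N]=0$, we have $\nabla_CN=\nabla_NC=0$ on $F$. So the Hessian of $u$ kills $\N$, and it vanishes on $TF\times TF$ because $F$ is totally geodesic. At $y$ it is annihilated by $\nabla Y$. Evaluating this on $(\bar N,\bar N)$ shows that the Hessian vanishes on $(b_Y,\bar N)$. Hence $\nabla_{c'}N=0$, and
\[
\frac{d}{dt}\log|f|=\frac{\beta(X',X')-e^t\beta(X',C)}{\beta(X',X')-2e^t\beta(X',C)+e^{2t}\beta(C,C)} .
\]
As $t\to-\infty$, this expression tends to $1$, or tends to $1/2$, or is identically zero. In each case $f$ is bounded on $(-\infty,0]$.
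\end{proof}

\begin{lemma}\label{lem.vanish}
Let $\nu$ be an invariant analytic density of weight $w$, defined on a connected neighborhood of the closure of $c$ in $M$. If $\nu$ vanishes along $F$ to order at least $r$, where $r\geq0$ and $2r>w$, then $\nu\equiv0$.
\end{lemma}

\begin{proof}
Suppose not, and let $r$ be the exact order. Represent $\nu$ by a function, using $g$. Then $\psi=\epsilon^{-w}\nu/u^r$ is an invariant function, not identically zero on $F$. Consider its restriction to the level set of $\rho$ in $F/\N$ through $c(t)$. By \eqref{eq.slow}, its order of vanishing $m$ at $c(t)$ is independent of $t$. So is the $g'$-norm of its leading Taylor term, which is nonzero.

Cover the closure of $c$ by finitely many relatively compact charts. In each, write $\nu=u_0^r\nu_0$, with $u_0$ a defining function of $F$. Then $\psi=\epsilon^{-w}(u_0/u)^r\nu_0$, and $|u_0/u|\lesssim\epsilon^2$ at $c(t)$ by Lemma \ref{lem.du}. The leading Taylor term of $\nu_0$ has bounded $g$-norm. So the $g'$-norm of the leading term of $\psi$ is $O(\epsilon^{2r-w+m})$, which tends to $0$. This is a contradiction.
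\end{proof}

\subsection{Proof of Proposition \ref{prop.compact}}

The density $g(X',X')$ has weight $2$ and vanishes to order at least $2$ along $F$. By Lemma \ref{lem.vanish}, it is zero. So $X'$ is a nonvanishing null field on a connected neighborhood of the closure of $c$.

Over this neighborhood, consider the frames in which $X'$ is represented by $E_1$. They form a principal bundle with group
\[
(e^{\R H}\times\OO(E))\ltimes\exp(e_1\wedge E+\g_1).
\]
The Lie algebra of the unipotent factor raises weights. Let $(i,j)$ be the lowest weight whose component in $\kappa$ is not identically zero on this bundle. The squared norm of that component is an invariant analytic density, of weight $-2(i+j)\le0$.

If $i+j>0$, Lemma \ref{lem.vanish} applies with $r=0$. If $i+j=0$, then $j<0$. The density then vanishes along $F$, because the frames of $\hat F$ are nonnegative, and the lemma applies with $r=1$. In both cases the density is zero. Hence $\kappa\equiv0$, contrary to the hypothesis. \qed

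\section{Absence of compact leaves implies inessentiality}\label{sec.metric}

By Propositions \ref{prop.dichotomy} and \ref{prop.compact}, $X$ has no zero, and $B$ is a finite union of disjoint compact Lorentzian submanifolds, possibly empty. Let $B'$ be one of them. It remains to construct an invariant metric.

\subsection{An invariant metric along $B'$}

The frames over $B'$ with $se_0=e_1$ form a $Q_1$-bundle $\hat B$, and they are all nonnegative. The part of $\hat B$ over a leaf is tangent to $\omega^{-1}(\g^{\geq0})$. So at each frame, $\omega(T\hat B)$ projects to a line $\R\,e_n\wedge J$ in $\g/\g^{\geq0}$, with $J\in\Span(e_0,E,e_{n+1})$.

The $e_{n+1}$-coordinate of $J$ is nonzero, because $B'$ is transverse to the hypersurfaces $F_x$. The group $\exp(e_0\wedge E)$ thus acts simply transitively on the possible $E$-components of $J$. The frames where this component vanishes form a flow-invariant subbundle $\hat B_1$, with group
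\[
(e^{\R H}\times\OO(E))\ltimes\exp(\mf{heis}\cap\g^1).
\]

Let $j\geq0$ be the largest integer such that all $D^r\kappa$ lie in $\V^{\geq j}$ on $\hat B$. It exists because $M$ is not conformally flat. The points over which all $D^r\kappa$ lie in $\V^{\geq j+1}$ form a proper analytic subset of $B'$. By Lemma \ref{lem.nonneg}(c), this subset is a union of leaves. These leaves are hypersurfaces of $B'$, so they are compact, as in the proof of Proposition \ref{prop.dichotomy}. The subset is therefore empty.

By compactness there is $r_1$ such that the $H_1$-eigencomponent $\Psi$ of $(D^r\kappa)_{r\le r_1}$ with eigenvalue $j$ vanishes nowhere on $\hat B_1$. The function $|\Psi|^2$ is invariant under the flow, under $\OO(E)$, and under $\exp(\mf{heis}\cap\g^1)$.

All weights of $\Psi$ satisfy $i+j\geq2$. So along each orbit $\hx e^{tH}$, the function $|\Psi|^2$ decreases from $\infty$ to $0$, with nonzero derivative. The frames where $|\Psi|=1$ thus form a smooth invariant subbundle, whose group fixes $e_0$. They define a smooth flow-invariant scalar product on $TM|_{B'}$ in the conformal class.

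\subsection{Proof of Theorem \ref{thm.flow}}

Extend this scalar product to a metric in $[g]$ near $B'$. A conformal change modifies the mean curvature vector of $B'$ by the normal gradient of the factor. So there is a unique $1$-jet of extension along $B'$ for which the mean curvature vanishes. By uniqueness, this $1$-jet is invariant under the flow.

A $1$-jet of metric in $[g]$ at $x$ corresponds to an orbit of $\OO(1,n-1)<G_0$ in $\hm_x$. We thus obtain an invariant reduction of $\hm|_{B'}$ to $\OO(1,n-1)$. Reduce it further by requiring the normal space of $B'$ to be represented by a fixed spacelike subspace $E'\subset\g_{-1}$.

For $\hx$ in this reduction and $\xi\in E'$, the map $(\hx,\xi)\mapsto\pi(\exp(\hx,\xi))$ descends to the normal bundle. For small $\delta$, it identifies the disc bundle $\{|\xi|<\delta\}$ with a neighborhood of $B'$. By \eqref{eq.equiv}, the flow preserves this neighborhood and the function $|\xi|^2$. The frames $\exp(\hx,\xi)$ define a smooth metric $g/\phi$ on it. This metric is well defined and invariant, because the structure group of the reduction fixes $e_0$.

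Do this for each component of $B$, with disjoint neighborhoods. Let $\chi\geq0$ be a smooth function of $|\xi|^2$, compactly supported in these neighborhoods and equal to $1$ on $B$. Then $q+\chi\phi$ represents an invariant density of weight $2$, which is positive everywhere. So
\[
\frac{g}{q+\chi\phi}
\]
is a smooth metric on $M$ for which $X$ is a Killing field. This completes the proofs of Theorems \ref{thm.flow} and \ref{thm.main}. \qed

\end{document}
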